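\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\numberwithin{equation}{subsection}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{corB}{Corollary B}
\newtheorem*{thmC}{Theorem C}

\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\BF}{{\mathbb F}}
\newcommand{\BP}{{\mathbb P}}
\newcommand{\Qb}{\bar{\mathbb Q}_\ell}
\newcommand{\rH}{{\mathrm H}}
\newcommand{\Hom}{{\rm Hom}}
\newcommand{\End}{{\rm End}}
\newcommand{\Sym}{{\rm Sym}}
\newcommand{\Sp}{{\rm Sp}}
\newcommand{\GSp}{{\rm GSp}}
\newcommand{\SL}{{\rm SL}}
\newcommand{\GL}{{\rm GL}}
\newcommand{\tr}{{\rm tr}}
\newcommand{\cyc}{\chi_{\rm cycl}}
\newcommand{\fsp}{{\mathfrak{sp}}}
\newcommand{\fsl}{{\mathfrak{sl}}}
\newcommand{\fpgl}{{\mathfrak{pgl}}}
\newcommand{\fd}{{\mathfrak d}}
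\newcommand{\ff}{{\mathfrak f}}
\newcommand{\fg}{{\mathfrak g}}
\newcommand{\fh}{{\mathfrak h}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\fs}{{\mathfrak s}}
\newcommand{\ft}{{\mathfrak t}}
\newcommand{\fu}{{\mathfrak u}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\cY}{{\mathcal Y}}

\begin{document}

\title[Open Galois orbits on character varieties]{An open image theorem for the Galois action\\ on $\ell$-adic character varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a smooth projective curve of genus at least two over a finitely generated field of characteristic zero. We show that almost every orbit of the absolute Galois group on a character variety of the geometric pro-$\ell$ fundamental group of $X$, with values in a simply connected semisimple $\ell$-adic group, is open. The stabilizer of a general point has open image in the group of symplectic similitudes of the tangent space. There is no condition on $X$ or on $\ell$; in particular, the Jacobian may have complex multiplication. Over a number field, it follows that the local systems which become arithmetic modulo some prime are $\ell$-adically dense. The proof combines the Hamiltonian nature of the Galois flow with a large image theorem for the Galois action on the Alexander module.
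\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

In this paper, we determine the size of the Galois orbit of a general $\ell$-adic local system with pro-$\ell$ monodromy on a projective curve. For semisimple structure groups the answer is the same for all curves of genus at least two: the orbit is open in the space of local systems.

Two classical theorems serve as our models. The first is Serre's theorem \cite{Se} that the Galois group of a number field has open image in the automorphism group of the Tate module of an elliptic curve without complex multiplication. The Tate module of a Jacobian governs the local systems of rank one, and for these the size of the orbits depends on the curve. For example, they form a space of dimension $2g$, while the orbits have dimension at most $g+1$ if the Jacobian has complex multiplication.

The second model is the theorem of Goldman \cite{Go2} and Pickrell--Xia \cite{PX} that the mapping class group of a closed surface acts ergodically on the components of its character varieties with values in a compact semisimple group. Goldman's argument rests on the symplectic form of \cite{Go1} and on Hamiltonian flows attached to Dehn twists. Pappas \cite{Pa} showed that the Galois action on $\ell$-adic deformation spaces has the same structure: it interpolates to analytic flows, and these are Hamiltonian on the kernel of the cyclotomic character. He asked whether this symplectic nature gives new information about the action. We will use it to prove an arithmetic counterpart of the ergodicity theorem.

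We now state the results. Let $k$ be a finitely generated extension of $\Q$, let $X$ be a smooth projective geometrically connected curve of genus $g\geq 2$ over $k$, and let $\ell$ be any prime. Write $\Pi$ for the maximal pro-$\ell$ quotient of the fundamental group of $\bar X=X\times_k\bar k$. It carries an outer action of $G_k={\rm Gal}(\bar k/k)$. Let
\[
\Delta={\rm Gal}(\bar k/k(J[\ell^\infty]))
\]
be the kernel of the action on the Tate module of the Jacobian $J$ of $X$.

Let $G$ be a simply connected semisimple group over $\Q_\ell$, with Lie algebra $\fg$, and set
\[
\cX=\{\rho:\Pi\to G(\Q_\ell)\ \hbox{continuous with open image}\}/G(\Q_\ell).
\]
This is an $\ell$-adic manifold of dimension $m=(2g-2)\dim G$ on which $G_k$ acts. Cup product and the Killing form give a symplectic form, with values in $\Q_\ell(-1)$, on the tangent space $T_\rho=\rH^1(\Pi,\fg)$. We write $\Sp(T_\rho)$, resp. $\GSp(T_\rho)$, for the group of automorphisms of $T_\rho$ which commute with $\End_G(\fg)$ and preserve the form, resp. multiply it by an element of $\Q_\ell^\times$. If $\fg$ is absolutely simple, these are the usual groups.

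\begin{thmA}
There is a $G_k$-stable open subset $\cU\subset\cX$, whose complement has measure zero, such that for every $[\rho]\in\cU$:
\begin{itemize}
\item[a)] The orbit of $[\rho]$ under $\Delta$, and hence under $G_k$, is open in $\cX$.
\item[b)] The stabilizer of $[\rho]$ in $\Delta$ has open image in $\Sp(T_\rho)$, and the stabilizer in $G_k$ has open image in $\GSp(T_\rho)$.
\end{itemize}
\end{thmA}

For example, if $\rho:\Pi\to\SL_d(\Z_\ell)$ lies in $\cU$, then its reduction modulo $\ell^n$ has at least $C\ell^{n(2g-2)(d^2-1)}$ non-isomorphic Galois conjugates, with $C>0$ independent of $n$. Restriction of scalars allows coefficients in any finite extension of $\Q_\ell$, and the case of $G^n$ shows that the diagonal orbit of almost every $n$-tuple of points is open. One cannot ask for a single orbit, since the conjugacy class of the image of $\rho$ is an invariant.

Suppose now that $k$ is a number field and that $\mathfrak p\nmid\ell$ is a prime of good reduction. A place of $\bar k$ above $\mathfrak p$ identifies $\Pi$ with the geometric pro-$\ell$ fundamental group of the reduction $X_{\mathfrak p}$. We say that $\rho$ is \emph{arithmetic modulo $\mathfrak p$} if, for some such place, it extends to a continuous homomorphism $\pi_1(X_{\mathfrak p})\to G(\Q_\ell)$. For $G=\SL_d$, such a $\rho$ comes from a cuspidal automorphic representation \cite{La}. For a fixed place, these points form a discrete set, by a theorem of Litt \cite{Li}. When the prime varies, they are dense:

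\begin{corB}
Let $k$ be a number field. For every non-empty open subset $\cU'\subset\cX$, there is a set of primes $\mathfrak p$ of positive density such that $\cU'$ contains a point which is arithmetic modulo $\mathfrak p$.
\end{corB}

The difficulty in Theorem A is that, for an arbitrary curve, one has no explicit elements of $\Delta$ to play the role of Dehn twists. We start instead from the action of $\Delta$ on the cohomology of the local systems of rank one, all of which it fixes.

\begin{thmC}
Let $k$ be a number field. For all characters $\chi:\Pi\to\Qb^\times$ outside a finite union of torsion translates of proper subtori, the Zariski closure of the image of $\Delta$ in ${\rm PGL}(\rH^1(\Pi,\chi))$ is ${\rm PGL}_{2g-2}$ or ${\rm PSp}_{2g-2}$.
\end{thmC}

Here is an outline of the proofs. The spaces $\rH^1(\Pi,\chi)$ form a vector bundle with a single singularity, at $\chi=1$, which is the cone over the null-correlation bundle on $\BP^{2g-1}$. A weight argument shows that the commutant of $\Delta$, and the Lie algebra of its monodromy group, give subbundles on this projective space. Then either the monodromy is large or $\Delta$ acts by scalars. We exclude the second case by a divisibility property of traces in the group rings of the finite abelian covers. We also show that the representation of $\Delta$ changes, to first order, when $\chi$ moves in any direction. This is done in \S 2.

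The symplectic form turns this linear information into motion on $\cX$. At a representation with values in a maximal torus, the results of \S 2 describe the quadratic and cubic terms of the Hamiltonians of $\Delta$. In \S 3 we show that Poisson brackets of these terms produce all $2$-jets at a nearby point. In \S 4 we carry this over to $\cX$ by analytic continuation and integrate the vector fields.

Let us mention some earlier work. Density of orbits on character varieties is known for the monodromy of suitable Lefschetz pencils \cite{KPS}, \cite{Ba}, and $\ell$-adic orbit closures of mapping class groups are studied for $\SL_2$ in \cite{GT}. For a single pointed curve of genus $\geq3$, Hain and Matsumoto \cite{HM} show that the Galois action on the unipotent fundamental group is as large as that of the mapping class group exactly when the image in $\GSp_{2g}$ is Zariski dense and two cycle classes, one of them the Ceresa class, are non-torsion. These conditions fail for many curves. Mochizuki's theorem \cite{Mo} holds for all curves and determines the centralizer of the Galois image in ${\rm Out}(\Pi)$, but it does not give the size of the orbits. The study of Galois actions on Alexander modules goes back to Ihara \cite{Ih}. The two groups in Theorem C also occur as the Tannakian groups of a curve in its Jacobian \cite{KW}, and Lawrence and Sawin \cite{LaS} twist by general characters to get large geometric monodromy in families. We take the flow from \cite{Pa}, which builds on Poonen \cite{Po} and is close to a construction in \cite{Li}. The formula for the Hamiltonians is due to Kontsevich \cite{Ko}. The method of testing Frobenius-stable loci at torsion characters is that of Esnault and Kerz \cite{EK}.

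Our argument uses the singularity at the trivial representation, and so it is confined to the pro-$\ell$ fundamental group. We do not know if the orbits are generically open in the deformation spaces of absolutely irreducible residual representations considered in \cite{Pa}. We also do not decide which of the two groups in Theorem C occurs for a given curve.

\medskip

\noindent{\bf Notations:} The valuation on $\Qb$ is normalized by $v_\ell(\ell)=1$, and $\cyc$ is the cyclotomic character. Cocycles and characters of profinite groups are continuous. A subscript such as $V_F$ denotes extension of scalars, and $(\ )^\vee$ is the linear dual. In characteristic zero we identify $\fpgl$ with $\fsl$. A vector with coordinates in an extension of $\Q_\ell$ is \emph{generic} if its coordinates are algebraically independent over $\Q_\ell$.

\section{Preliminaries}

We first collect the arithmetic results that we use, then define the Lie algebra of $\Delta$, and finally prove a lemma on vector bundles over projective space. Until the end of \S\ref{ss:proofA}, $k$ is a number field. It is enough to prove Theorems A and C after a finite extension of $k$, and we will make such extensions freely.

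\subsection{Fundamental groups and weights}\label{ss:facts}
Choose $x\in X(k)$ and a non-zero tangent vector at $x$. Let $\tilde\Pi$ be the pro-$\ell$ fundamental group of $\bar X-\{x\}$ at this tangential base point. It is free on generators $a_1,b_1,\ldots,a_g,b_g$ such that $c=\prod_i[a_i,b_i]$ generates the inertia group at $x$, and $\Pi$ is its quotient by the relation $c=1$. The group $G_k$ acts continuously on $\tilde\Pi$, with $\sigma(c)=c^{\cyc(\sigma)}$. In particular, $\Delta$ fixes $c$.

Both groups have abelianization $H=T_\ell J$. Set $V=\Hom(H,\Q_\ell)$, with the symplectic form
\[
\langle u,u'\rangle=\sum\nolimits_i \big(u(a_i)u'(b_i)-u(b_i)u'(a_i)\big).
\]
Fix a Frobenius element $\varphi\in G_k$ at a prime of good reduction, of norm $q$ prime to $\ell$. A finite dimensional space on which some $\varphi^n$ acts has \emph{weight $w$} if the eigenvalues are algebraic numbers with all complex absolute values equal to $q^{-nw/2}$. The action of $\varphi$ on $V$ is semisimple of weight $1$.

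A torsion-free quotient $H_S$ of $H$ defines a \emph{subtorus} $S={\rm Spec}(R_S)$, where
\[
\Lambda_S=\Z_\ell[\![H_S]\!],\qquad R_S=\Lambda_S\otimes_{\Z_\ell}\Qb .
\]
The ring $R_S$ is a regular Noetherian Jacobson domain whose maximal ideals are the characters $H_S\to\Qb^\times$ (see \cite[\S 3.1]{EK}). We write $K_S$ for its fraction field and $S^\circ=S-\{1\}$. For $H_S=H$, we write $\cT$, $R$, $K$ instead of $S$, $R_S$, $K_S$.

We will use the following three facts.

\begin{itemize}
\item[(F)] If $\chi\neq1$ has finite order, then $\rH^1(\Pi,\chi)$ has weight $1$ and is a semisimple $\Delta$-module.
\item[(B)] The Galois image on the $\ell$-adic Tate module of an abelian variety over a number field contains an open subgroup of the scalars $\Z_\ell^\times$ (Bogomolov \cite{Bo}).
\item[(EK)] A closed subset of $\cT$ which is stable under a power of $\varphi$ is a finite union of translates of subtori by torsion characters. In particular, its torsion points are dense in it (Esnault--Kerz \cite[Theorem 1.7, Lemma 3.1]{EK}).
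\end{itemize}

To see (F), let $X_\chi$ be the cyclic \'etale cover given by $\ker\chi$. Its degree is a power of $\ell$, so it has potentially good reduction at our prime. The space $\rH^1(\Pi,\chi)$ is a summand of $\rH^1(\bar X_\chi,\Qb)$ for the action of the stabilizer of $\chi$ in $G_k$, and $\Delta$ is normal in this stabilizer. Now apply the theorems of Weil and of Faltings \cite{Fa}.

\subsection{The Galois Lie algebra}\label{ss:Lie}
Let $\hat\ff$ be the Lie algebra of the $\Q_\ell$-unipotent completion of $\tilde\Pi$. The $n$-th quotient of its lower central series has weight $-n$. Hence, the weights of $\varphi$ split this series and identify $\hat\ff$ with the degree completion of the free Lie algebra $\ff$ on $H\otimes\Q_\ell$. The element $\log c$ is an eigenvector of weight $-2$, so it is equal to $\omega=\sum_i[a_i,b_i]$. Here and below, $a_i$, $b_i$ also denote the corresponding basis of $H$.

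Let $\fd_n$ be the space of derivations of $\ff$ which raise the degree by $n$ and kill $\omega$, and set $\fd=\bigoplus_{n\geq1}\fd_n$. Each $\sigma\in\Delta$ has a logarithm $\log\sigma\in\prod_{n\geq 1}\fd_n$. The closed $\Q_\ell$-span $\hat\fu$ of these logarithms is a Lie algebra. It is stable under $\varphi$, and $\fd_n$ has weight $-n$. Therefore $\hat\fu$ is the completion of a graded Lie subalgebra
\[
\fu\subset\fd .
\]

Let $F$ be a commutative $\Q_\ell$-algebra and regard $v\in V_F$ as a character of $\ff$. Every $u\in V_F$ extends uniquely to a cocycle $\tilde u:\ff\to F$, that is, a linear map with $\tilde u([x,y])=v(x)\tilde u(y)-v(y)\tilde u(x)$. We have $\tilde u(\omega)=\langle v,u\rangle$. For $\delta\in\fd$, the map $\tilde u\circ\delta$ is again a cocycle, and we denote its restriction to $H$ by $\theta_\delta(v)u$. If $\delta\in\fd_n$, the matrix $\theta_\delta(v)\in\End(V_F)$ is a homogeneous polynomial of degree $n$ in $v$. It kills $v$ and its image lies in $v^\perp$. The map $\delta\mapsto-\theta_\delta(v)$ is a representation of $\fd$. When $v$ is part of a basis, it induces a representation on the free module
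\[
N_v=v^\perp/Fv
\]
of rank $2g-2$. This module has a symplectic form, which $\fd$ need not preserve.

\subsection{The null-correlation bundle}
Let $W\subset V_{\Qb}$ be a subspace of codimension at most $1$, and let $\BP(W)$ be the space of lines in $W$. The spaces $N_v$ are the fibers of a vector bundle $\cN$ on $\BP(W)$, the cohomology of the monad
\[
\cO(-1)\xrightarrow{\ v\ } V\otimes\cO\xrightarrow{\langle v,\ \rangle}\cO(1).
\]

\begin{lemma}\label{null}
a) A subbundle $\cB\subset\End(\cN)$ whose fibers are semisimple unital subalgebras is equal to $\cO$ or to $\End(\cN)$.

b) The bundle $\End(\cN)$ is not a direct sum of line bundles.

c) If $W=V_{\Qb}$, every endomorphism of the bundle $\End(\cN)$ is $\Sp(V_{\Qb})$-equivariant.
\end{lemma}

\begin{proof}
We have $c_1(\cN)=0$, $c_2(\cN)=1$. Since $\dim W\geq 2g-1>g$, there are $v,v'\in W$ with $\langle v,v'\rangle\neq0$. On the line $L$ that they span, $\cN$ is the trivial bundle with fiber $\{v,v'\}^\perp$. Part (b) follows, since $\End(\cN)$ is trivial on $L$ and has $c_2\neq0$.

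An endomorphism of $\cN$ lifts to the monad \cite[Ch. II, Lemma 4.1.3]{OSS}. It is thus given by $f\in\End(V_{\Qb})$ and scalars $a,b$ with $fv=av$ and $\langle v,fu\rangle=b\langle v,u\rangle$, for all $v\in W$ and all $u$. Taking $u\in W$ gives $a=b$. Then $f-a$ kills $W$ and has image in $W^\perp\subset W$, so $(f-a)^2=0$. Hence $\cN$ is indecomposable.

The center of $\cB$ is finite \'etale over the simply connected $\BP(W)$ and has no non-trivial idempotents, so it is $\cO$. Since ${\rm Br}(\BP(W))=0$, we get $\cB=\End(\cN_1)$ and $\cN=\cN_1\otimes\cN_2$, for bundles $\cN_i$ of some ranks $r_i$. After opposite twists, both are trivial on $L$. On a plane through $L$, the bundle $\cN_i(-1)$ then has no $\rH^0$ and no $\rH^2$, so $c_2(\cN_i)=\dim\rH^1(\cN_i(-1))\geq0$ by Riemann--Roch. Now $1=r_2c_2(\cN_1)+r_1c_2(\cN_2)$ forces $r_1=1$ or $r_2=1$. This proves (a).

In (c), $\cN$ is the homogeneous bundle given by the standard representation of the second factor of the Levi subgroup ${\mathbb G}_m\times\Sp_{2g-2}$. Hence $\End(\End(\cN))$ is a sum of irreducible homogeneous bundles with highest weights of the form $(0,\lambda_2,\ldots,\lambda_g)$. Such a weight is dominant for $\Sp_{2g}$ only if it is zero. By the Borel--Weil theorem, all global sections are invariant.
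\end{proof}

\section{The Galois action on the Alexander module}

In this section we prove Theorem C and its infinitesimal version, Theorem \ref{metabelian}. The latter is the only property of $\fu$ that will be needed afterwards. Throughout, $S$ is a $G_k$-stable subtorus of codimension at most $1$ in $\cT$, and $W=\Hom(H_S,\Qb)$.

\subsection{The Alexander bundle}
Let $Z_S$ be the module of $1$-cocycles of $\tilde\Pi$ with values in $\Lambda_S$, for the tautological character. It is free of rank $2g$. The coboundary map and evaluation at $c$ give a complex
\begin{equation}\label{complex}
\Lambda_S\to Z_S\to\Lambda_S(-1)
\end{equation}
on which $G_k$ acts semilinearly and $\Delta$ acts linearly. Up to sign and order, the entries of both maps are the elements $[a_i]-1$, $[b_i]-1$. Therefore the middle cohomology is a vector bundle $\cE$ of rank $2g-2$ on $S^\circ$, with fibers $\cE_\chi=\rH^1(\Pi,\chi)$. Its formation commutes with restriction from $\cT$ to $S$.

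The logarithm identifies the completion $\hat R_S$ of $R_S$ at $1$ with the ring of formal power series on $W$. Let $v\in V\otimes\hat R_S$ be the tautological vector. Cocycles of $\tilde\Pi$ with values in a unipotent module are the same as cocycles of $\hat\ff$. So, over $\hat R_S$, the complex (\ref{complex}) becomes
\[
\hat R_S\xrightarrow{\ v\ }V\otimes\hat R_S\xrightarrow{\langle v,\ \rangle}\hat R_S(-1).
\]
Here $\varphi$ acts through its linear action on $V$, and $\sigma\in\Delta$ acts on the middle term by $\exp(-\theta_{\log\sigma}(v))$. In particular, on the punctured spectrum of $\hat R_S$, the bundle $\cE$ is the pull-back of $\cN$.

\begin{prop}\label{purity}
Let $B\subset\End(\cE_{K_S})$ be a $\varphi$-stable $K_S$-subspace on which the trace form is non-degenerate. Then the orthogonal projector onto $B$ is regular on $S^\circ$. On the punctured spectrum of $\hat R_S$, it is the pull-back of an endomorphism of the bundle $\End(\cN)$ on $\BP(W)$.
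\end{prop}

\begin{proof}
The subspace $B$ extends to a subbundle $\cB$ over a $\varphi$-stable open set $U\subset S^\circ$ whose complement has codimension $\geq2$. The discriminant of the trace form is a non-zero equivariant map $(\det\cB)^{\otimes2}\to\cO_U$. Suppose that it has a zero. By (EK), it vanishes at a torsion point $\chi\in U$, say to order $j\geq1$. Its leading term is a non-zero map
\[
(\det\cB_\chi)^{\otimes2}\to\fm_\chi^j/\fm_\chi^{j+1}=\Sym^j(H_S\otimes\Qb)
\]
which commutes with a power of $\varphi$. The source has weight $0$ by (F), and the target has weight $-j$. This is a contradiction. So the projector is regular on $U$, hence on $S^\circ$.

The endomorphisms of $\End(\cE)$ on the punctured spectrum of $\hat R_S$ form the product of the spaces $\rH^0(\BP(W),\End(\End(\cN))(n))$. The stabilizer of $W$ in $\GSp(V_{\Qb})$ acts algebraically on the $n$-th space, and a scalar $t$ acts by $t^{-n}$. Hence the eigenvalues of $\varphi$ on this space are monomials of total degree $-n$ in its eigenvalues on $V$, and so have weight $-n$. Our projector is fixed by $\varphi$, so it lies in the factor with $n=0$.
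\end{proof}

\subsection{A divisibility argument}
The next result shows that $\Delta$ acts non-trivially. Its proof uses the integral structure of (\ref{complex}).

\begin{prop}\label{nonscalar}
The group $\Delta$ does not act on $\cE_{K_S}$ by scalars.
\end{prop}

\begin{proof}
Suppose that it does. Then it acts by scalars on every fiber over $S^\circ$. By (B), there is $\gamma\in G_k$ which acts on $H$ by a scalar $\lambda\in1+\ell^2\Z_\ell$, $\lambda\neq1$. For $n\geq1$, set
\[
\gamma_n=\gamma^{\ell^{n+2}},\qquad \Lambda_n=\Z_\ell[H_S/\ell^nH_S].
\]
Then $\gamma_n$ acts $\Lambda_n$-linearly on the free module $Z_S\otimes\Lambda_n$.

Let $\chi\neq1$ be a character of $H_S/\ell^nH_S$. We claim that all the eigenvalues of $\gamma_n$ on $\cE_\chi$ are equal. By (B) for the Jacobian of $X_\chi$, some $\sigma$ in the stabilizer of $\chi$ acts on its Tate module by $\lambda^e$, with $e\geq1$. Then $\sigma$ acts by a scalar on $\cE_\chi$, and $\sigma^{-1}\gamma^e\in\Delta$. So $\gamma^e$ acts on $\cE_\chi$ by a scalar, and the ratios of the eigenvalues of $\gamma_n$ are roots of unity. To prove the claim, it is enough to show that these eigenvalues are $\equiv1$ modulo $\ell^2$.

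Let $\fm$ be the maximal ideal of $\Lambda_S$. Since $\gamma$ is trivial on $\fm/\fm^2$ and on $Z_S/\fm Z_S=\Hom(H,\BF_\ell)$, we have $(\gamma-1)^iZ_S\subset\fm^iZ_S$. The elements of $\chi(\fm)$ have valuation $\geq\ell^{-n}$. So, after applying $\chi$, the $i$-th term of
\[
\gamma_n-1=\sum_{i=1}^{\ell^{n+2}}\binom{\ell^{n+2}}{i}(\gamma-1)^i
\]
takes values of valuation at least $n+2-v_\ell(i)+i\ell^{-n}$. This is $\geq2$ if $v_\ell(i)\leq n$, and also if $v_\ell(i)>n$, since then $i\ell^{-n}\geq\ell$. The claim follows.

For $\sigma=\gamma_n^{\pm1}$, put $\tau(\sigma)=\tr(\sigma\,|\,Z_S\otimes\Lambda_n)-1-\cyc(\sigma)^{-1}\in\Lambda_n$, and let
\[
f_n=\tau(\gamma_n)\tau(\gamma_n^{-1})-(2g-2)^2\in\Lambda_n.
\]
For $\chi\neq1$, the number $\chi(\tau(\sigma))$ is the trace of $\sigma$ on $\cE_\chi$, and so $\chi(f_n)=0$ by the claim. Thus $f_n$ is a $\Z_\ell$-multiple of the sum of the elements of $H_S/\ell^nH_S$. Since $H_S$ has rank $\geq2g-1\geq3$, the value of $f_n$ at the trivial character is divisible by $\ell^{3n}$.

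We can also compute this value. The element $\gamma_n$ acts on $V$ by $\nu=\lambda^{-\ell^{n+2}}$, and $\cyc(\gamma_n)^{-1}=\nu^2$. With $\epsilon=(\nu-1)^2/\nu$, the value is
\[
(2g-\nu-\nu^{-1})^2-(2g-2)^2=\epsilon\,(\epsilon-4g+4).
\]
Since $g\neq1$, its valuation is $2n+O(1)$. For large $n$, this is a contradiction.
\end{proof}

\subsection{The monodromy group}

\begin{prop}\label{irred}
Every open subgroup of $\Delta$ acts absolutely irreducibly on $\cE_{K_S}$.
\end{prop}

\begin{proof}
After enlarging $k$, it is enough to treat $\Delta$. Choose elements of $\Delta$ which form a basis of its $K_S$-span in $\End(\cE_{K_S})$, and a torsion point $\chi\neq1$ at which they stay independent. They give a basis of the span of $\Delta$ in $\End(\cE_\chi)$. This algebra is semisimple by (F), so its trace form is non-degenerate. The same then holds over $K_S$, and so $\cE_{K_S}$ is a semisimple $\Delta$-module.

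Its commutant $B$ is a $G_k$-stable semisimple algebra, so Proposition \ref{purity} applies to it. We obtain a bundle of unital subalgebras of $\End(\cN)$, of rank $\dim B$, with non-degenerate trace form on each fiber. The fibers are therefore semisimple. By Lemma \ref{null} (a), $B$ is $K_S$ or $\End(\cE_{K_S})$, and Proposition \ref{nonscalar} excludes the second case.
\end{proof}

Now take $S=\cT$. Let $\fh\subset\fsl(\cE_K)$ be the derived algebra of the Lie algebra of the Zariski closure of $\Delta$ in $\GL(\cE_K)$. By Proposition \ref{irred}, it is semisimple and non-zero. It is also $G_k$-stable. Proposition \ref{purity} and Lemma \ref{null} (c) show that it gives a homogeneous bundle of Lie subalgebras of $\fsl(\cN)$.

For a symplectic space $N$, we have $\fsl(N)=\fsp(N)\oplus\wedge^2_0N$, where the second summand is zero, or is irreducible and not closed under brackets. So the only non-zero Lie subalgebras of $\fsl(N)$ which are stable under $\fsp(N)$ are $\fsp(N)$ and $\fsl(N)$. With $\hat K$ the fraction field of $\hat R$, we conclude that
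\begin{equation}\label{dichotomy}
\fh_{\hat K}=\fsp(N_v)\quad\hbox{or}\quad\fh_{\hat K}=\fsl(N_v).
\end{equation}

\begin{proof}[Proof of Theorem C]
In the first case of (\ref{dichotomy}), the $\fh$-invariant alternating forms on $\cE_K$ make up a line, which extends to a line bundle of non-degenerate forms on a $\varphi$-stable dense open set. So in both cases there is a $\varphi$-stable dense open $U\subset\cT^\circ$ on which the fiber $\fh_\chi$ is a symplectic or special linear Lie algebra of $\cE_\chi$, and on which $\Delta$ acts irreducibly on $\fh_\chi$. By (EK), the complement of $U$ has the required form.

For $\chi\in U$, the Zariski closure of $\Delta$ in ${\rm PGL}(\cE_\chi)$ lies in the adjoint group of $\fh_\chi$, and its Lie algebra is $0$ or $\fh_\chi$. Since $\Delta$ is trivial on $\Hom(H,\BF_\ell)$, it acts on $Z_\cT$ through a pro-$\ell$ group. So if the Lie algebra were $0$, the image would be a non-trivial finite $\ell$-group. The centralizer in $\fh_\chi$ of a non-trivial central element would then be a proper non-zero $\Delta$-stable subspace, which is impossible.
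\end{proof}

\subsection{Variation with the character}
Let $F$ be a field containing $\Q_\ell$ and let $0\neq v\in V_F$. For $u\in V_F$, the module $N_{v+\varepsilon u}$ over the dual numbers $F[\varepsilon]$ is an extension of the $\fu_F$-module $N_v$ by itself. Its class modulo scalars defines a linear map
\[
\kappa_v:V_F\to\rH^1(\fu_F,\fpgl(N_v)).
\]

\begin{thm}\label{metabelian}
Suppose that $v$ is generic.

a) The image of $\fu_F$ in $\fpgl(N_v)$ is $\fsp(N_v)$ or $\fsl(N_v)$.

b) The map $\kappa_v$ is injective.
\end{thm}

\begin{proof}
Both statements are unaffected by field extension, so they do not depend on the generic pair $(F,v)$. We take $F=\hat K$ and $v$ tautological.

a) The $\hat R$-span of the matrices $\theta_\delta(v)$, $\delta\in\fu$, is closed, so it contains $\theta_\delta(v)$ for all $\delta\in\hat\fu$. Hence the image of $\fu_F$ is normalized by $\Delta$, and it is non-zero by Proposition \ref{nonscalar}. By (\ref{dichotomy}), it is stable under $\fsp(N_v)$, and (a) follows.

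b) An element $u\in V$ gives the derivation $\partial_u$ of $R$ with $\partial_u[h]=u(h)[h]$ for $h\in H$. On $\hat R$ it is the derivative in the direction $u$. We extend this notation linearly to $u\in V_K$ and $u\in V_{\hat K}$.

Suppose that $\kappa_v(u)=0$ with $u\neq0$. The module $N_{v+\varepsilon u}$ is the base change of $N_v$ by $1+\varepsilon\partial_u$. So $\partial_u$ lifts to a derivation $\nabla$ of the ring $\End(N_v)$ which commutes with the action of $\fu$. Let $M$ be the finite $\hat R$-module of sections of $\End(\cE)$ on the punctured spectrum of $\hat R$. After clearing denominators, $\nabla$ preserves $M$ and is continuous on it. It therefore commutes with $\hat\fu$, and so with $\Delta$.

In a basis of $\cE_K$, we can write $\nabla=\partial_u+{\rm ad}(y)$ with $y$ of trace zero. It commutes with $\Delta$ exactly when
\begin{equation}\label{horizontal}
\partial_u(\sigma)\sigma^{-1}+y-\sigma y\sigma^{-1}\quad\hbox{is scalar for all }\sigma\in\Delta .
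\end{equation}
These conditions are linear in $(u,y)$, with coefficients in $K$. So the subspace $V_0\subset V_K$ of those $u$ for which there is a solution over $K$ is non-zero. It is $G_k$-stable, and by Proposition \ref{irred} each $u\in V_0$ has a unique lift $\nabla_u$.

The subspace $V_0$ is defined over $\Qb$. Indeed, it gives a $\varphi$-equivariant rational map from $\cT$ to a Grassmannian of $V_{\Qb}$. Take a torsion point $\chi$ in its domain. If the map were not constant, its leading term at $\chi$ would be a non-zero equivariant map from a cotangent space of the Grassmannian, of weight $0$, to some $\fm_\chi^j/\fm_\chi^{j+1}$, of weight $-j<0$.

Consider the prime divisors of $\cT$ along which $\nabla_u$ has a pole for some $u\in V_0\cap V_{\Qb}$. They form a finite $G_k$-stable set. Suppose that one of them passes through $1$. By (EK), it is a subtorus $S$ of codimension $1$, and after enlarging $k$ it is $G_k$-stable. Write (\ref{horizontal}) in a basis of $\cE$ at the generic point of $S$. The first term is regular there, so the leading polar coefficient of $y$ is a non-zero element of $\fsl(\cE_{K_S})$ which commutes with $\Delta$. This contradicts Proposition \ref{irred} for $S$.

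Therefore, for $0\neq u\in V_0\cap V_{\Qb}$, the derivation $\nabla_u$ has no pole near $1$ and preserves $M$. It follows that the Fitting ideals of $M$ are stable under $\partial_u$. The one which defines the non-free locus contains a power of the maximal ideal. So it contains a power of a linear form $x$ with $\partial_ux=1$, and hence it contains $1$. Thus $M$ is free. But $M$ is the completion of the graded module $\bigoplus_n\rH^0(\End(\cN)(n))$, and this contradicts Lemma \ref{null} (b).
\end{proof}

\section{Hamiltonians and their jets}

This section is purely algebraic. We let $\fu$ act on the quadratic cone which describes the representations close to the trivial one, and we deduce from Theorem \ref{metabelian} that this action is as large as possible to first order. We fix an algebraically closed field $F$ of infinite transcendence degree over $\Q_\ell$, and write $V$, $\fu$, $\fg$, $G$ for their base changes to $F$.

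\subsection{The Hamiltonians}\label{ss:ham}
We identify $V\otimes\fg$ with the space of Lie algebra homomorphisms $A:\ff\to\fg$. It has the symplectic form $\Omega$ which is the product of $\langle\ ,\ \rangle$ and the Killing form. Up to sign, the moment map for the action of $G$ is
\[
\mu(A)=A(\omega)=\sum\nolimits_i[Aa_i,Ab_i].
\]
An element $\delta\in\fd_n$ gives the $G$-invariant polynomial vector field $\xi_\delta(A)=(A\circ\delta)|_H$, which kills $\mu$.

This vector field is Hamiltonian (cf. \cite{Ko}). Indeed, the relation $\delta\omega=0$ says that the tensor $\tau_\delta=\sum_i(\delta a_i\otimes b_i-\delta b_i\otimes a_i)$, of degree $n+2$, is invariant under cyclic permutations. Hence the $G$-invariant polynomial
\[
h_\delta(A)=\frac{1}{n+2}\,\tr\,\tau_\delta({\rm ad}\,A)
\]
satisfies $dh_\delta=\Omega(\xi_\delta,\ )$. We extend $\delta\mapsto h_\delta$ linearly. The functions $h_\delta$, $\delta\in\fu$, form a Lie algebra under the Poisson bracket.

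We call a point $A$ of $\mu^{-1}(0)$ \emph{regular} if its centralizer in $\fg$ is zero, or equivalently if $\mu$ is smooth at $A$. A formal slice to the $G$-orbit of $A$ in $\mu^{-1}(0)$ is then symplectic of dimension $m$. We call it the \emph{reduction} at $A$. Restriction of invariant functions to the reduction respects Poisson brackets. Let $\fg_i$ be the simple factors of $\fg$, and set
\[
m_i=(2g-2)\dim\fg_i,\qquad s=\sum\nolimits_i m_i(m_i+1)/2 .
\]

\begin{thm}\label{jets}
There is a regular point $A$ of $\mu^{-1}(0)$, over an extension of $F$, such that the $2$-jets of the functions $h_\delta$, $\delta\in\fu$, on the reduction at $A$ span a space of dimension at least $m+s$ modulo constants.
\end{thm}

The proof occupies the rest of this section.

\subsection{A non-split extension}\label{ss:ext}
The definitions of $\mu$ and $\xi_\delta$ make sense for any Lie algebra. We apply them to the one with basis $t_1,t_2,e_1,e_2,e_3$ whose non-zero brackets are
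\[
[t_1,e_1]=e_1,\quad[t_2,e_2]=e_2,\quad[t_1,e_3]=[t_2,e_3]=[e_2,e_1]=e_3 .
\]
Let $A=v_1\otimes t_1+v_2\otimes t_2+\sum_ju_j\otimes e_j$ and $v_3=v_1+v_2$, with all $v_j\neq 0$. Then
\[
\xi_\delta(A)=\sum\nolimits_j\theta_\delta(v_j)u_j\otimes e_j+\eta_\delta(u_1,u_2)\otimes e_3,
\]
where $\eta_\delta$ is bilinear in $u_1,u_2$ and polynomial in $v_1,v_2$. For fixed $v_1,v_2$, these vector fields are linear in the coordinates $(u_1\otimes u_2,u_3)$. So they make $(V\otimes V)\oplus V$ into a $\fu$-module. The $e_3$-component of $\mu$ is the invariant linear form $\langle v_3,u_3\rangle+\langle u_2,u_1\rangle$ on this module.

Take the kernel of this form on $(v_1^\perp\otimes v_2^\perp)\oplus V$, and divide it by the span of $(0,v_3)$ and of the vectors $(v_1\otimes u,u)$ with $u\in v_2^\perp$. This span is a submodule, because the point $(u_1,u_2,u_3)=(v_1,u,u)$ is the conjugate of $(0,u,0)$ by $\exp(-{\rm ad}\,e_1)$. We obtain an extension of $\fu$-modules
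\begin{equation}\label{extension}
0\to N_{v_3}\to M(v_1,v_2)\to N_{v_1}\otimes v_2^\perp\to0 .
\end{equation}

\begin{lemma}\label{nonsplit}
If the pair $(v_1,v_2)$ is generic, then {\rm(\ref{extension})} does not split.
\end{lemma}

\begin{proof}
It is enough to treat one generic pair. We take $(v,tw)$ over $F(\!(t)\!)$, where $(v,w)$ is a generic pair over $F$. Using $w^\perp$ for $v_2^\perp$, we can define the extension over $F[\![t]\!]$. Let $z$ be a cocycle which represents it, with values in the free $F[\![t]\!]$-module
\[
L=\Hom(N_v\otimes w^\perp,N_{v+tw}).
\]
At $t=0$, the action on $w^\perp$ is trivial. For $0\neq u\in w^\perp$, the map $(u_1\otimes u,u_3)\mapsto u_1+\varepsilon u_3$ then identifies the preimage of $N_v\otimes u$ with $N_{v+\varepsilon u}$. So the image of the class of $z$ in
\begin{equation}\label{target}
\Hom\big(w^\perp,\rH^1(\fu,\fpgl(N_v))\big)
\end{equation}
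is the restriction of $\kappa_v$. By Theorem \ref{metabelian} (b), it has rank $2g-1>1$.

Suppose that $t^jz=dy$ with $y\in L$ and $j\geq0$ minimal. Then $j\geq1$, and the reduction of $y$ modulo $t$ is non-zero and invariant. By Theorem \ref{metabelian} (a), it is $f\otimes{\rm id}$, for a non-zero linear form $f$ on $w^\perp$. The class of $t^{-1}dy$ modulo $t$ is the obstruction to lifting this invariant to $L/t^2L$. The first order variation of $w^\perp$ contributes only scalar endomorphisms of $N_v$ to this obstruction, so its image in (\ref{target}) is $\pm f\otimes\kappa_v(w)$, of rank exactly $1$. But $t^{-1}dy=t^{j-1}z$ has image of rank $2g-1$ or $0$. This is a contradiction.
\end{proof}

\subsection{Taylor expansion at an abelian point}
Let $T\subset G$ be a maximal torus, with Lie algebra $\ft$ and roots $\Sigma$. Choose root vectors $e_\alpha$ such that $e_\alpha$ and $e_{-\alpha}$ have Killing product $1$. Fix $A_0\in V\otimes\ft$ such that the vectors $\alpha(A_0)\in V$, for $\alpha$ simple, form a generic tuple. Set
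\[
v_\alpha=\alpha(A_0),\qquad N_\alpha=N_{v_\alpha}.
\]
If $\beta\neq\pm\alpha$, the pair $(v_\alpha,v_\beta)$ is generic. As vector spaces, $N_\alpha$ and $N_{-\alpha}$ are equal.

We write tangent vectors at $A_0$ as $A_\ft+\sum_\alpha u_\alpha\otimes e_\alpha$, with $A_\ft\in V\otimes\ft$ and $u_\alpha\in V$. The differential of $\mu$ sends such a vector to $\sum_\alpha\langle v_\alpha,u_\alpha\rangle e_\alpha$. Hence
\[
Q=\ker(d\mu)/[\fg,A_0]=(V\otimes\ft)\oplus\bigoplus\nolimits_{\alpha\in\Sigma}N_\alpha .
\]
This is a symplectic representation of $T$. Its moment map is
\[
\mu_T=\sum\nolimits_{\alpha>0}\langle u_\alpha,u_{-\alpha}\rangle[e_\alpha,e_{-\alpha}].
\]

The vector field $\xi_\delta$ vanishes on $V\otimes\ft$. Its linear part at $A_0$ acts on $u_\alpha$ by $\theta_\delta(v_\alpha)$. Since this linear part is symplectic, the $\fu$-modules $N_\alpha$ and $N_{-\alpha}$ are dual. The expansion of $h_\delta$ at $A_0$ starts with the quadratic term
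\begin{equation}\label{quadratic}
h_\delta^{(2)}=\sum\nolimits_{\alpha>0}\langle\theta_\delta(v_\alpha)u_\alpha,u_{-\alpha}\rangle .
\end{equation}
Let $\fu'\subset\fu$ be the ideal of those $\delta$ with $\theta_\delta(v_\alpha)=0$ for all $\alpha$. For $\delta\in\fu'$, the expansion starts with a cubic term $h_\delta^{(3)}$. Since $h_\delta$ is $G$-invariant, these initial terms are invariant under $T$ and under translation by $[\fg,A_0]$. We view them as functions on $Q$. Let $\cC$ be the space of the functions $h_\delta^{(3)}$, $\delta\in\fu'$. It is a $\fu$-submodule of $\Sym^3(Q^\vee)^T$.

Let $\fh_\alpha$ be the image of $\fu$ in $\fpgl(N_\alpha)$. By Theorem \ref{metabelian}, it is simple and contains $\fsp_\alpha=\fsp(N_\alpha)$. We identify $y\in\fh_\alpha$ with the function $\langle yu_\alpha,u_{-\alpha}\rangle$ on $Q$. We write $V_\alpha^\vee$ for the space of linear forms in $\alpha(A_\ft)\in V$. Finally, a \emph{triangle} is a set $\tau=\{\alpha,\beta,\gamma\}$ of roots with sum zero. For a triangle, we put
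\[
M_\tau=N_\alpha^\vee\otimes N_\beta^\vee\otimes N_\gamma^\vee\subset\Sym^3(Q^\vee),\qquad\cC_\tau=\cC\cap(M_\tau\oplus M_{-\tau}).
\]

\begin{prop}\label{taylor}
a) Every element of $\fh_\alpha$ is of the form $h_\delta^{(2)}$, with $\delta\in\fu$.

b) The space $\cC$ contains $V_\alpha^\vee\cdot\fh_\alpha$.

c) For every triangle $\tau$, the projection $\cC_\tau\to M_\tau$ is surjective.
\end{prop}

\begin{proof}
a) We first show that the maps $\fu\to\fh_\alpha$, $\alpha>0$, have distinct kernels. Let $\delta$, $\delta'$ be homogeneous elements of $\fu$ which are defined over $\Q_\ell$. The Killing product of their images in $\fh_\alpha$ is $p(v_\alpha)$, where $p$ is a homogeneous polynomial of positive degree over $\Q_\ell$ which does not depend on $\alpha$. We can choose $\delta,\delta'$ with $p\neq0$. If $\alpha$ and $\beta$ gave the same kernel, we would have $p(v_\alpha)=p(v_\beta)$, which is impossible for a generic pair.

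Since the $\fh_\alpha$ are simple, it follows that $\fu/\fu'\to\prod_{\alpha>0}\fh_\alpha$ is surjective. Its kernel $\mathfrak r$ consists of tuples of endomorphisms of $V$ which kill $v_\alpha$, have image in $v_\alpha^\perp$, and are scalar on $N_\alpha$. So $\mathfrak r$ is solvable, and a Levi subalgebra $\fs\subset\fu/\fu'$ is isomorphic to $\prod_{\alpha>0}\fh_\alpha$. Now (a) follows from (\ref{quadratic}).

The $\fs$-constituents of $\mathfrak r$ are trivial or of the form $N_\alpha$, $\alpha\in\Sigma$. Let $L$ be a finite dimensional $\fu/\fu'$-module which has no such $\fs$-constituent. A cocycle of $\fu/\fu'$ with values in $L$ can be changed by a coboundary so that it vanishes on $\fs$. Its restriction to $\mathfrak r$ is then $\fs$-equivariant, hence zero. Therefore,
\begin{equation}\label{restriction}
\rH^1(\fu,L)\to\Hom(\fu',L)\quad\hbox{is injective.}
\end{equation}

b) Apply (\ref{quadratic}) at the point $A_0+A_\ft$. For $\delta\in\fu'$, we find that the part of $h_\delta^{(3)}$ which is trilinear in $A_\ft$, $u_\alpha$, $u_{-\alpha}$ is
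\[
\langle(\partial_u\theta_\delta)(v_\alpha)u_\alpha,u_{-\alpha}\rangle,\qquad u=\alpha(A_\ft).
\]
The endomorphism of $N_\alpha$ that appears here lies in $\fh_\alpha$ modulo scalars. Indeed, in the symplectic case $\theta_\delta(v)$ is symplectic modulo scalars on $N_v$ for all $v$, and it vanishes at $v_\alpha$. So we obtain an equivariant map $\fu'\to V^\vee\otimes\fh_\alpha$, whose image has the form $U\otimes\fh_\alpha$. Up to sign, its contraction with $u\in V$ is the restriction of $\kappa_{v_\alpha}(u)$ to $\fu'$. By Theorem \ref{metabelian} (b) and (\ref{restriction}) for $L=\fpgl(N_\alpha)$, this is non-zero when $u\neq0$. Hence $U=V^\vee$. Finally, $(V\otimes\ft)^\vee\cdot\fh_\alpha$ is an $\fs$-isotypic component of $\Sym^3(Q^\vee)^T$, so $\cC$ contains its own projection to this component.

c) The group $\Hom(N_\alpha\otimes v_\beta^\perp,N_{\alpha+\beta})$ is a module to which (\ref{restriction}) applies. So Lemma \ref{nonsplit}, for the pair $(v_\alpha,v_\beta)$, gives $\delta\in\fu'$ such that $\eta_\delta:N_\alpha\otimes v_\beta^\perp\to N_{\alpha+\beta}$ is non-zero. The part of $\xi_\delta$ which is bilinear in $u_\alpha,u_\beta$ is $\eta_\delta(u_\alpha,u_\beta)\otimes[e_\beta,e_\alpha]$. Therefore the $M_\tau$-component of $h_\delta^{(3)}$ is a non-zero multiple of $\langle\eta_\delta(u_\alpha,u_\beta),u_\gamma\rangle$, and does not vanish. The $\fs$-module $M_\tau$ is irreducible, and the only other constituent of $\Sym^3(Q^\vee)^T$ which can be isomorphic to it is $M_{-\tau}$. This proves (c).
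\end{proof}

\subsection{Poisson brackets}\label{ss:brackets}
Let $\mathfrak G$ be the Lie algebra of $T$-invariant polynomials on $Q$ which is generated, under the Poisson bracket, by $\cC$ and the functions $h_\delta^{(2)}$. Set
\[
\cP_\alpha=\fsp_\alpha+\sum\nolimits_{\tau\ni\alpha}\cC_\tau\ \subset\ \mathfrak G .
\]
These functions do not involve $A_\ft$, and $\{\fsp_\alpha,\cP_\alpha\}=\cP_\alpha$.

At a point $w\in\mu_T^{-1}(0)$ with all $u_\alpha\neq0$, the stabilizer in $T$ is finite and $\mu_T$ is smooth. We can then form the reduction of $Q$ by $T$ at $w$. It is a product of factors of dimensions $m_i$.

\begin{lemma}\label{span}
We can choose $w$ so that the cotangent space of the reduction is spanned by the differentials of the elements of the spaces $V_\alpha^\vee$ and $\cP_\alpha$, $\alpha\in\Sigma$.
\end{lemma}

\begin{proof}
Call a root \emph{exceptional} if $g=2$ and it belongs to a factor of $\fg$ of rank $1$. We choose $w$ so that $u_\alpha$ and $u_{-\alpha}$ are linearly independent for every root which is not exceptional. If $g\geq3$, we can do this with all $\langle u_\alpha,u_{-\alpha}\rangle=0$. If $g=2$, we use that the positive roots of a simple factor of rank $\geq2$ satisfy a linear relation with no zero coefficient, since each is in the span of the others.

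By Proposition \ref{taylor} (c), for each triangle $\tau$ there is $f=f_\tau+f_{-\tau}\in\cC_\tau$ with $f_\tau(w)\neq0$. A rescaling $u_\alpha\mapsto z_\alpha u_\alpha$, with $z_{-\alpha}=z_\alpha^{-1}$, preserves $\mu_T$ and multiplies $f_{\pm\tau}$ by $(z_\alpha z_\beta z_\gamma)^{\pm1}$. So we can also assume that $f_\tau(w)\neq f_{-\tau}(w)$, for all $\tau$.

Let $(\dot A_\ft,\dot u_\alpha)$ be a tangent vector to $\mu_T^{-1}(0)$ at $w$ which is killed by our differentials. Then $\dot A_\ft=0$. The functions in $\fsp_\alpha$ give $\dot u_\alpha u_{-\alpha}+u_\alpha\dot u_{-\alpha}=0$ in $\Sym^2N_\alpha$. If $\alpha$ is exceptional, the equation $d\mu_T=0$ gives the same relation in $\wedge^2N_\alpha$, so it holds in $N_\alpha\otimes N_\alpha$. In both cases, it follows that $\dot u_\alpha=r_\alpha u_\alpha$, for scalars with $r_{-\alpha}=-r_\alpha$. The derivative of the function $f$ above is then
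\[
(r_\alpha+r_\beta+r_\gamma)(f_\tau(w)-f_{-\tau}(w)).
\]
So $r_{\alpha+\beta}=r_\alpha+r_\beta$ whenever $\alpha$, $\beta$, $\alpha+\beta$ are roots. By induction on the height, $r_\alpha=\alpha(y)$ for some $y\in\ft$, and the vector is tangent to the $T$-orbit.
\end{proof}

\begin{prop}\label{limitjets}
For this $w$, the $2$-jets of the elements of $\mathfrak G$ on the reduction span a space of dimension at least $m+s$ modulo constants.
\end{prop}

\begin{proof}
Let $x,y\in V_\alpha^\vee$, $h\in\fsp_\alpha$ and $f\in\cP_\alpha$. We know that $f$ and $xh$ lie in $\mathfrak G$, and we have
\[
\begin{aligned}
\{xh,f\}&=x\{h,f\},&\qquad\{xh,xf\}&=x^2\{h,f\},\\
\{xf,yf\}&=\{x,y\}f^2,&\{x^2f,yf\}&=2\{x,y\}xf^2 .
\end{aligned}
\]
The bracket between $V_\alpha^\vee$ and $V_\beta^\vee$ takes constant values, and it is a perfect pairing unless $\alpha$ and $\beta$ are orthogonal. Since $\{\fsp_\alpha,\cP_\alpha\}=\cP_\alpha$, we obtain in turn
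\[
f,\ xf,\ x^2f,\ f^2,\ xf^2\in\mathfrak G .
\]

Write $x_0$, $f_0$ for the values at $w$. There is $f\in\fsp_\alpha$ with $f_0\neq0$, and the differential of $(x-x_0)f$ is $f_0\,dx$. So, by Lemma \ref{span}, the differentials of the elements of $\mathfrak G$ fill the cotangent space, which has dimension $m$.

Let $\mathfrak i$ be the Lie algebra of quadratic terms of those elements of $\mathfrak G$ whose differential on the reduction vanishes at $w$. It remains to show that $\dim\mathfrak i\geq s$. The cotangent space of the $i$-th factor of the reduction is an orthogonal sum $U\oplus U'$, where $U$ is spanned by the $dx$, and $U'$ by the $df$, for the roots $\alpha$ of $\fg_i$. We will show that $\Sym^2(U\oplus U')\subset\mathfrak i$.

The functions $(x-x_0)^2f$ give $\Sym^2V_\alpha^\vee\subset\mathfrak i$. If $\mathfrak i$ contains $\Sym^2U_1$ and $\Sym^2U_2$, and $\{U_1,U_2\}\neq0$, then it contains $\Sym^2(U_1+U_2)$, because $\{a^2,b^2\}=4\{a,b\}ab$. Since the Dynkin diagram of $\fg_i$ is connected, we get $\Sym^2U\subset\mathfrak i$. Next, $dx\cdot df\in\mathfrak i$ for $x\in V_\alpha^\vee$, $f\in\cP_\alpha$: use $(x-x_0)f$ if $f_0=0$, and $(x-x_0)(f-f_0)f$ otherwise. Taking brackets with $\Sym^2U$ gives $U\cdot U'\subset\mathfrak i$. Finally, $\{ae,be\}=\{a,b\}e^2$ for $a,b\in U$ and $e\in U'$, so $\Sym^2U'\subset\mathfrak i$.
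\end{proof}

\subsection{Proof of Theorem \ref{jets}}
Lift $Q$ to a $T$-stable subspace of $\ker(d\mu)$, and choose $v'_\alpha\in V$ with $\langle v_\alpha,v'_\alpha\rangle=1$. For $w'\in Q$ and scalars $z_\alpha$, we have
\[
t^{-2}\mu\Big(A_0+tw'+t^2\sum\nolimits_\alpha z_\alpha v'_\alpha\otimes e_\alpha\Big)=\mu(w')+\sum\nolimits_\alpha z_\alpha e_\alpha+O(t).
\]
The $\ft$-component of $\mu(w')$ is $\mu_T(w')$. So, at $t=0$, the right hand side is a smooth map of $(w',z)$ near $w'=w$. Let $w({\bf y})$, ${\bf y}=(y_1,\ldots,y_m)$, be a formal slice to the $T$-orbit of $w$ in $\mu_T^{-1}(0)$. By Hensel's lemma, there is a point of $\mu^{-1}(0)$ over $F[\![t,{\bf y}]\!]$ of the form
\[
A(t,{\bf y})=A_0+t\,w({\bf y})+O(t^2),
\]
and $\mu$ is smooth at the $F(\!(t)\!)$-point $A=A(t,0)$.

The pull-back of $t^{-2}\Omega$ by ${\bf y}\mapsto A(t,{\bf y})$ has coefficients in $F[\![t,{\bf y}]\!]$, and modulo $t$ it is the symplectic form of the slice $w({\bf y})$. In particular, it is non-degenerate. Since the $G$-orbits lie in the kernel of $\Omega$ on $\mu^{-1}(0)$, it follows that $A(t,{\bf y})$ is a slice at $A$. It also follows that the Poisson bracket of this form preserves $F[\![t,{\bf y}]\!]$ and reduces to the bracket of the slice $w({\bf y})$.

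Let $\mathfrak L$ be the intersection of $F[\![t,{\bf y}]\!]$ with the $F(\!(t)\!)$-span of the functions $h_\delta(A(t,{\bf y}))$, $\delta\in\fu$. This is a Lie algebra. It contains $t^{-2}h_\delta$ for $\delta\in\fu$, and $t^{-3}h_\delta$ for $\delta\in\fu'$, which reduce modulo $t$ to $h_\delta^{(2)}(w({\bf y}))$ and $h_\delta^{(3)}(w({\bf y}))$. So the reduction of $\mathfrak L$ contains the restriction of $\mathfrak G$. Jets which are independent modulo $t$ are independent over $F(\!(t)\!)$, and the theorem follows from Proposition \ref{limitjets}. \qed

\section{The Galois flow and open orbits}

We now return to the group $G$ over $\Q_\ell$. We place each representation in an irreducible rigid analytic space which also contains the trivial representation. The vector fields of the Galois flow are defined on all of this space, and Theorem \ref{jets} computes their generic rank.

\subsection{The manifold $\cX$}
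Let $\pi$ be the discrete surface group with generators $a_i,b_i$, so that $\Pi$ is its pro-$\ell$ completion. For an open pro-$\ell$ subgroup $P\subset G(\Q_\ell)$, let $\cR_P$ be the set of surjections $\Pi\to P$. Since the Frattini subgroup of $P$ is open, $\cR_P$ is open in $\Hom(\pi,G)(\Q_\ell)$. Its points have Zariski dense image. Hence they are smooth points, and the adjoint group acts freely and properly on the set of all such points. So $\cX$ is a manifold of dimension $m$, covered by the images of the submersions $\cR_P\to\cX$, and it carries Goldman's form \cite{Go1}. There are only countably many $P$.

The group $\Sp(T_\rho)$ has dimension $s$. The action of $G_k$ on the tangent bundle of $\cX$ commutes with $\End_G(\fg)$, and it multiplies the form by $\cyc^{-1}$, by the functoriality of cup product (cf. \cite[\S 6.1]{Pa}).

\subsection{The space of residually trivial representations}
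Let $E$ be a finite extension of $\Q_\ell$ which splits $G$, with ring of integers $\cO$, uniformizer $\varpi$ and residue field $\BF$. Let $\cG$ be the Chevalley model of $G_E$ over $\cO$.

\begin{lemma}\label{conjugate}
Given $P$, we can choose $E$ so that a $G(E)$-conjugate of $P$ lies in the kernel of $\cG(\cO)\to\cG(\BF)$.
\end{lemma}

\begin{proof}
The group $P$ fixes the barycenter of a facet of the building of $G_E$. After a ramified extension, this point is conjugate to the vertex given by $\cG$. So we can assume that $P\subset\cG(\cO)$. Its image in $\cG(\BF)$ is an $\ell$-group, which we can conjugate into the unipotent radical of a standard Borel subgroup. Over a further ramified extension, choose an element $t$ of the maximal torus with $0<v_\ell(\alpha(t))<v_\ell(\varpi)$ for all positive roots $\alpha$. By the Iwahori factorization, $tPt^{-1}$ has trivial reduction.
\end{proof}

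Let $\mathscr A$ be the completed local ring of $\cG^{2g}$ at the identity of the special fiber. It is a power series ring over $\cO$, and it classifies the lifts to $\cG$ of the trivial homomorphism $\tilde\Pi\to\cG(\BF)$. Hence $G_k$ acts on it, continuously for the topology given by the maximal ideal $\fm$. The rigid generic fiber of $\mathscr A$ is an open polydisk $\cD$. Let $\cY\subset\cD$ be the closed subspace given by $\rho(c)=1$. Let $\cY^\circ\subset\cY$ be the Zariski open subset where the map $\rho\mapsto\rho(c)$ is smooth, that is, where $\rH^0(\Pi,\fg)=0$.

\begin{lemma}\label{connected}
The space $\cY^\circ$ is smooth and connected.
\end{lemma}

\begin{proof}
Let $\cH=\Hom(\pi,\cG)\subset\cG^{2g}$, which is locally cut out by $\dim G$ equations. For a finite extension $\BF'$ of $\BF$, the formula of Frobenius gives
\[
|\cH(\BF')|=|\cG(\BF')|^{2g-1}\sum\nolimits_\psi\psi(1)^{2-2g},
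\]
where $\psi$ runs over the irreducible characters of $\cG(\BF')$. For large $\BF'$ this group is a product of quasisimple groups, so the sum tends to $1$ by \cite[Theorem 1.1]{LiS}. By the Lang--Weil estimate, the special fiber of $\cH$ is irreducible of dimension $(2g-1)\dim G$. Hence $\cH$ is a flat local complete intersection along its special fiber.

The special fiber has a smooth point. Indeed, take $(t,1,y,1,\ldots,1)$, where $t$ is an element of the maximal torus on which no root is trivial, and $y$ is a product of non-trivial elements of the simple root groups. The image of the differential of the commutator map contains $({\rm Ad}\,t-1){\rm Lie}\,\cG$, which is the sum of the root spaces. Modulo these, $({\rm Ad}\,y-1){\rm Lie}\,\cG$ contains the simple coroots, which span the Lie algebra of the torus because $\cG$ is simply connected. So the special fiber is reduced.

The generic fiber of $\cH$ is normal, since it has rational singularities by a theorem of Herbig, Schwarz and Seaton \cite{HSS}, valid for all semisimple groups and $g\geq2$. By Serre's criterion, $\cH$ is normal along its special fiber. Its completed local ring at the identity is thus a normal domain. The rigid generic fiber $\cY$ of this ring is normal and connected \cite[Lemma 7.3.5]{dJ}, hence irreducible, and its Zariski open subsets are connected \cite{Co}.
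\end{proof}

\subsection{The flow}\label{ss:flow}
We recall the construction of \cite[\S 7]{Pa}, \cite{Po}, in a form which includes $\ell=2$. An element $\sigma\in\Delta$ fixes the trivial representation and its tangent space $\Hom(H,{\rm Lie}\,\cG)$. So it acts trivially on $\fm/\fm^2$. It follows that $\sigma-1$ raises the $\fm$-adic order on $\mathscr A$ by at least $1$, and $\sigma^{\ell^n}-1$ raises it by at least $n+1$. On the closed polydisk of radius $r$, with $|\varpi|\leq r<1$, the elements of $\fm^i$ have norm $\leq r^i$. Therefore
\[
X_\sigma=\sum_{i\geq1}\frac{(-1)^{i-1}}{i}(\sigma-1)^i
\]
converges to a vector field on $\cD$. Moreover, for $n$ large in terms of $r$, the binomial series for $(\sigma^{\ell^n})^t$ is analytic on the product of this polydisk with the disk $|t|\leq1$, and its derivative at $t=0$ is $\ell^nX_\sigma$. For $t\in\Z_\ell$, it is given by an element of $\Delta$, since $\Delta$ is compact. The field $X_\sigma$ is tangent to $\cY$, because $\sigma$ fixes $c$.

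The completion of $\cD$ at the trivial representation classifies the homomorphisms from $\tilde\Pi$ to the formal group of $G_E$. By \S\ref{ss:Lie}, it is the completion of $V\otimes\fg_E$ at $0$. Under this identification, $\cY$ corresponds to $\mu^{-1}(0)$, and $X_\sigma$ corresponds to $\pm\xi_{\log\sigma}$.

\subsection{Proof of Theorem A}\label{ss:proofA}
Let $\tilde\cY$ be the space of tuples $(\rho,z_1,\ldots,z_m)$, where $\rho\in\cY$ and the $z_j$ are Zariski tangent vectors to $\cY$ at $\rho$. These tuples are representations with coefficients in the algebra $B=E[\varepsilon_1,\ldots,\varepsilon_m]/(\varepsilon_1,\ldots,\varepsilon_m)^2$. The part $\tilde\cY^\circ$ above $\cY^\circ$ is a vector bundle, so it is smooth and connected. On $\tilde\cY$, consider the lifts of the vector fields $X_\sigma$, $\sigma\in\Delta$, together with the infinitesimal conjugations by $\fg\otimes B$. We claim that at some point of $\tilde\cY^\circ$ they span a space of dimension at least
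\[
r_0=(m+1)\dim G+m+s .
\]

Make the same construction with the cone $\mu^{-1}(0)$ and the fields $\xi_\delta$, $\delta\in\fu$. Take the point $A$ of Theorem \ref{jets}, and tangent vectors $z_j$ which give a basis for the tangent space of the reduction. At this tuple, the conjugations span a space of dimension $(m+1)\dim G$. The quotient by this space is the tangent space to the frame bundle of the reduction. The value there of the lift of a Hamiltonian vector field is equivalent to the $2$-jet of its Hamiltonian modulo constants. So the rank is $\geq r_0$.

Consequently, the product of some minor of size $r_0$ of these vector fields with some minor of size $\dim G$ of $d\mu$ is not nilpotent in the coordinate ring of the cone of tuples. This ring is graded, so it embeds in its completion at the vertex, which is a completed local ring of $\tilde\cY$. The nilradical of this local ring is closed, and the $\log\sigma$ span a dense subspace of $\hat\fu$. By multilinearity, some such product is still not nilpotent when the $\xi_\delta$ are replaced by fields $X_\sigma$. This proves the claim. So there is a minor of size $r_0$ which is a non-zero analytic function on $\tilde\cY^\circ$. By connectedness, it is non-zero in every local ring of $\tilde\cY^\circ$.

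Now fix $P$ and choose $E$ as in Lemma \ref{conjugate}. Conjugation gives a Galois equivariant map $\cR_P\to\cY^\circ(E)$, which identifies the completed local rings after extension of scalars to $E$. So our minor is given by a non-zero convergent power series near each tuple $(\rho,z_1,\ldots,z_m)$ over $\cR_P$, and its zero set has measure zero. Let $\cU\subset\cX$ be the set of points $[\rho]$ for which the rank is $\geq r_0$ at some tuple that gives a basis $z$ of $T_\rho$. This set is open and $G_k$-stable, and its complement has measure zero by Fubini's theorem.

Let $[\rho]\in\cU$, with such a basis $z$. Let $\mathcal F$ be the bundle over $\cX$ of the frames in which the symplectic form and the action of $\End_G(\fg)$ have the same matrices as in $z$. It is a principal $\Sp(T_\rho)$-bundle, so it has dimension $m+s$, and $\Delta$ acts on it. By the definition of $\cU$, there are $\sigma_1,\ldots,\sigma_{m+s}\in\Delta$ whose vector fields span the tangent space of $\mathcal F$ at $z$. By \S\ref{ss:flow}, for large $n$ the map
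\[
\Z_\ell^{m+s}\to\mathcal F,\qquad(t_j)\mapsto\sigma_1^{\ell^nt_1}\cdots\sigma_{m+s}^{\ell^nt_{m+s}}(z),
\]
is analytic, with invertible derivative at $0$. Hence $\Delta z$ is open in $\mathcal F$. Projecting to $\cX$ gives (a), and intersecting with the fiber over $[\rho]$ gives the first part of (b).

The compact set $G_k[\rho]$ is a union of open $\Delta$-orbits, so there are finitely many of them. Therefore the stabilizer of $[\rho]$ has open image in $G_k/\Delta$, and so its image under $\cyc$ is open. This gives the second part of (b).

Finally, let $k$ be finitely generated over $\Q$. Spread $X$ out to a smooth projective family over a smooth $\Q$-variety with function field $k$, and choose a closed point, with residue field $k_0$. Specialization identifies the geometric pro-$\ell$ fundamental groups of the two fibers. The outer action of $G_k$ factors through its quotient, the fundamental group of the base, so its image contains the image of $G_{k_0}$. The same then holds for the subgroups which act trivially on $H$. Since $k_0$ is a number field, we can take for $\cU$ the union of the $G_k$-translates of the set found for $k_0$. \qed

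\subsection{Proof of Corollary B}
By Theorem A, there are a point $[\rho]\in\cU\cap\cU'$ and an element $\sigma_0$ of its stabilizer which does not have the eigenvalue $1$ on $T_\rho$. We can take $\sigma_0$ in an open subgroup of $G_k$ which acts on $\mathscr A$. This action is continuous, so as $\sigma$ tends to $\sigma_0$, the power series which give $\sigma$ converge to those which give $\sigma_0$ in the Gauss norm of every closed polydisk in $\cD$. The same then holds in a small chart of $\cX$ around $[\rho]$. By Hensel's lemma, every $\sigma$ in some coset $\sigma_0G_{k'}$, with $k'/k$ finite Galois, has a fixed point in $\cU'$.

By the Chebotarev density theorem, the primes $\mathfrak p\nmid\ell$ of good reduction which have a Frobenius element $\sigma$ in this coset form a set of positive density. For such a $\sigma$, let $[\rho']\in\cU'$ be a fixed point, and lift $\sigma$ to $\tilde\sigma\in\pi_1(X_{\mathfrak p})$. There is $h\in G(\Q_\ell)$ with
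\[
\rho'(\tilde\sigma\gamma\tilde\sigma^{-1})=h\rho'(\gamma)h^{-1},\qquad\hbox{for all }\gamma\in\Pi .
\]
The element $h$ normalizes the compact open subgroup $\rho'(\Pi)$, and this normalizer is compact. Since $\pi_1(X_{\mathfrak p})$ is the semidirect product of the geometric fundamental group with $\tilde\sigma^{\hat\Z}$, sending $\tilde\sigma$ to $h$ defines a continuous extension of $\rho'$ to $\pi_1(X_{\mathfrak p})$. \qed

\end{document}
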